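\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbf R}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\con}{\nabla}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mlemma}[thm]{Main Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Shadows with constant intrinsic volumes]
{Convex Bodies whose Shadows have Constant Intrinsic Volumes}
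\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\section{Introduction.}

By a \emph{convex body} we mean a compact convex set $K\subset\R^n$
that has interior points. Its \emph{shadows} are its orthogonal
projections $K|a^\bot$ onto hyperplanes. The \emph{intrinsic volumes}
$V_j$ of a shadow are defined by Steiner's formula
\begin{equation}\label{steiner}
V_{n-1}\big((K+tB)|a^\bot\big)
=\sum_{j=0}^{n-1}\kappa_{n-1-j}\,V_j(K|a^\bot)\,t^{n-1-j},
\qquad t\ge0,
\end{equation}
where $B$ is the unit ball and $\kappa_i$ is the volume of the unit
ball of $\R^i$. Up to constant factors, $V_1$, $V_{n-2}$ and $V_{n-1}$
are the mean width, surface area and volume of the shadow. The
function $a\mapsto V_{n-1}(K|a^\bot)$ is the \emph{brightness} of $K$.

\begin{theorem}\label{thm:odd}
Let $n\ge3$ be odd. A convex body in $\R^n$ whose shadows all have the
same intrinsic volumes is a Euclidean ball.
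\end{theorem}

No smoothness or symmetry is assumed. The shadows of $K$ have equal
mean widths exactly when $K$ has constant width. So for $n=3$ the
theorem says that a body of constant width and constant brightness is
a ball. Nakajima~\cite{Nakajima} proved this in 1926 for $C^2$
boundaries, and Howard~\cite{Howard} proved it for all convex bodies
by means of planar quasiconformal maps. Our proof uses an integral
identity in their place, and is new also for $n=3$.

In higher dimensions the known extensions of Nakajima's theorem
concern the \emph{$j$-brightness}, which is the function
$P\mapsto V_j(K|P)$ on $j$-dimensional subspaces. Howard and
Hug~\cite{HH:smooth} showed that a body with $C^2$ support function
and with constant $i$- and $j$-brightness, $i<j$, is a ball, leaving
aside the pairs $(1,n-1)$ and $(n-2,n-1)$. For many pairs the
smoothness was removed in \cite{Howard,HH:Nakajima,Hug}. When $n\ge4$
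each of these results needs the $j$-brightness to be constant for some
$j$ with $2\le j\le n-2$. They do not apply here, because
$V_j(K|a^\bot)$ records only the average of the $j$-brightness over
the subspaces of $a^\bot$. It is also known that a body with congruent
shadows is a ball (see \cite[Thm~5.2]{Montejano}). In odd dimensions
Theorem~\ref{thm:odd} replaces congruence by the equality of finitely
many numbers. No single one of the $V_j$ suffices, by the examples of
Firey~\cite{Firey}.

In even dimensions we use a topological argument as well, and this
part of the proof needs some smoothness.

\begin{theorem}\label{thm:even}
Let $n\ge10$ be even. A convex body in $\R^n$ with $C^3$ boundary whose
shadows all have the same intrinsic volumes is a Euclidean ball.
\end{theorem}

Thus among smooth bodies the characterization holds in every dimension
$n\ge3$, except possibly $4$, $6$ and $8$. We do \emph{not} settle the
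question, raised in \cite{HH:smooth,HH:Nakajima}, of whether constant
width and constant brightness alone characterize the ball when
$n\ge4$. Our proofs use $V_1$ and all the $V_j$ with $j$ even
(Remark~\ref{rmk:half}). For $n=4$ the two problems are equivalent.

Like the results of Chakerian~\cite{Chakerian} and
Howard~\cite{Howard}, ours hold relative to a gauge body. The next
definition is from~\cite{Howard}.

\begin{definition}
A \emph{regular gauge} is a convex body $K_0=-K_0$ that has a Euclidean
ball as a Minkowski summand and is itself a Minkowski summand of a
Euclidean ball.
\end{definition}

This class contains every origin symmetric body with $C^2$ boundary of
positive curvature. Write $w_K(u)$ for the width of $K$ in the
direction $u$.

\begin{theorem}\label{thm:rel}
Let $K_0$ be a regular gauge and $K$ a convex body in $\R^n$, $n\ge3$.
Suppose that $w_K$ is a constant multiple of $w_{K_0}$ and that, for
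each of $\lfloor (n-1)/2\rfloor$ distinct numbers $t\ge0$, the
brightness of $K+tK_0$ is a constant multiple of the brightness of
$K_0$. Suppose also that either
\begin{enumerate}
\item $n$ is odd, or
\item $n\ge10$ is even and the support function of $K$ is $C^3$ on the
unit sphere.
\end{enumerate}
Then $K$ is homothetic to $K_0$.
\end{theorem}

The case $n=3$, $t=0$ is Theorem~2 of \cite{Howard}. In the Euclidean
setting we also obtain the following.

\begin{corollary}
Let $K$ be a body of constant width in $\R^n$, with $n\ge3$ odd.
\begin{enumerate}
\item Unless $K$ is a ball, at most $(n-3)/2$ of the parallel bodies
$K+tB$, $t\ge0$, have constant brightness.
\item If $n=5$ and the shadows of $K$ have constant volume and constant
surface area, then $K$ is a ball.
\end{enumerate}
\end{corollary}

Section~\ref{sec:prelim} recalls the facts about convex bodies that we
need. Section~\ref{sec:newton} derives an integral identity for the
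height functions associated with a $C^{1,1}$ function on the sphere.
In Section~\ref{sec:reduce} the hypotheses are turned into equations
for the odd part of the support function, and the odd dimensional case
is reduced to two lemmas about the rank of its Hessian. These are
proved in Section~\ref{sec:main}. Section~\ref{sec:even} completes the
even dimensional case, using the $K$-theory of real projective space.

\section{Preliminaries on convexity.}\label{sec:prelim}

Put $d=n-1$ and let $\s^d$ be the unit sphere of $\R^n$. Integrals
with no indicated domain or measure are over $\s^d$ with respect to
surface measure. We identify both $T_u\s^d$ and $T_{-u}\s^d$ with
$u^\bot$. For a $C^{1,1}$ function $f$ on $\s^d$ set
\[
\phi_f(u)=f(u)u+\con f(u),\qquad A_f(u)=f(u)I+\con^2f(u).
\]
If $\tilde f$ is the extension of $f$ that is positively homogeneous of
degree one, then $\phi_f$ is the gradient of $\tilde f$ along $\s^d$.
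The Hessian of $\tilde f$ at $u$ annihilates $u$, and its restriction
to $u^\bot$ is $A_f(u)$. Thus $\phi_f\colon\s^d\to\R^n$ is Lipschitz,
$A_f$ is essentially bounded, and for almost all $u$
\begin{equation}\label{deriv}
\phi_f'(u)=A_f(u)\ \text{ is a self-adjoint map of }u^\bot .
\end{equation}
If $f$ is even, then $A_f$ is even. If $f$ is odd, then $\phi_f$ is
even and $A_f$ is odd. See \cite[Sec.~3]{Howard} for these facts.

The support function of a convex body is
$h_K(u)=\max_{y\in K}\la y,u\ra$, and $w_K(u)=h_K(u)+h_K(-u)$. The next
statement combines Proposition~2.3, which is due to Hug, and Lemma~3.8
of \cite{Howard}. (We use the numbering of the arXiv version.)

\begin{prop}\label{prop:bright}
If a convex body $K$ is a Minkowski summand of a Euclidean ball, then
$h=h_K$ is $C^{1,1}$, and for every unit vector $a$
\[
V_d(K|a^\bot)=\frac12\int|\la a,u\ra|\det A_h(u).
\]
\end{prop}

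Let $K_0$ be a regular gauge with support function $h_0$, and write
$A_0=A_{h_0}$. By the definition there are $0<r\le R$ such that
$h_0-r$ and $R-h_0$ are support functions of compact convex sets. Their
homogeneous extensions are convex, and so
\begin{equation}\label{pinch}
rI\le A_0\le RI\qquad\text{almost everywhere.}
\end{equation}
If $w_K=w_{K_0}$, then $K+(-K)=2K_0$. Hence $K$, and every $K+tK_0$ with
$t\ge0$, is a summand of a ball. Moreover
\begin{equation}\label{split}
h_K=h_0+p,\qquad p(u)=\tfrac12\big(h_K(u)-h_K(-u)\big),
\end{equation}
and $p$ is an odd function of class $C^{1,1}$.

We also use two classical uniqueness theorems; see
\cite[App.~C.2]{Gardner}.

\begin{prop}\label{prop:inj}
Let $f$ be an even function on $\s^d$.
\begin{enumerate}
\item If $f$ is bounded and measurable and $\int|\la a,u\ra|f(u)=0$ for
all $a\in\s^d$, then $f=0$ almost everywhere.
\item If $f$ is continuous and its integral over $\s^d\cap a^\bot$
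vanishes for all $a\in\s^d$, then $f=0$.
\end{enumerate}
\end{prop}

\section{Newton tensors and height functions.}\label{sec:newton}

For a linear map $M$ of a $d$-dimensional space, define $\sigma_j(M)$ by
$\det(tI+M)=\sum_{j=0}^d\sigma_j(M)t^{d-j}$. The \emph{Newton tensors}
of a self-adjoint map $A$ are
\[
T_0=I,\qquad T_k=\sigma_k(A)I-T_{k-1}A\quad(1\le k\le d).
\]
If $e_1,\dots,e_d$ is an orthonormal basis with $Ae_i=\lambda_ie_i$,
then $e_i$ is an eigenvector of $T_k$. Its eigenvalue is the $k$-th
elementary symmetric function of the $\lambda_l$ with $l\ne i$. In
particular
\begin{equation}\label{trace}
\tr T_k=(d-k)\sigma_k(A),
\end{equation}
and $T_{d-1}$ is the adjugate of $A$. If $A$ has rank $m\ge1$ and $P$
is the orthogonal projection onto its kernel, the same description
gives
\begin{equation}\label{rankm}
T_m=\sigma_m(A)P,\qquad AT_m=0,\qquad AT_{m-1}=\sigma_m(A)(I-P).
\end{equation}

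For smooth functions the next result is classical
(cf.~Reilly~\cite{Reilly}).

\begin{prop}\label{prop:div}
Let $p$ be a function on $\s^d$, and let $T_k$ be the Newton tensors of
$A=A_p$. If $p$ is $C^3$, then $\dv T_k=0$. If $p$ is $C^{1,1}$, then
\begin{equation}\label{weakdiv}
\int\tr(T_k\con\xi)=0
\end{equation}
for every Lipschitz vector field $\xi$ on $\s^d$.
\end{prop}

\begin{proof}
Let $p$ be $C^3$. Since the Hessian of $\tilde p$ annihilates the normal
to the sphere, $\con A$ is the restriction to $T\s^d$ of the third
derivative of $\tilde p$. So in an orthonormal frame $\con_iA_{lj}$ is
symmetric in all three indices. Also
$\con_j\sigma_k(A)=\tr(T_{k-1}\con_jA)$. Therefore
\[
(\dv T_k)_j=\con_j\sigma_k(A)-\sum_{i,l}(T_{k-1})_{il}\con_iA_{lj}
-\sum_l(\dv T_{k-1})_lA_{lj},
\]
and the first two terms on the right cancel. By induction $\dv T_k=0$.
The divergence theorem applied to $T_k\xi$ gives \eqref{weakdiv}.

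If $p$ is only $C^{1,1}$, let
$p_\e(u)=\int_{SO(n)}p(gu)\rho_\e(g)\,dg$, where $\rho_\e$ is a smooth
approximate identity on $SO(n)$. The functions $p_\e$ are smooth, and
the tensors $A_{p_\e}$ are uniformly bounded and tend to $A$ in $L^1$.
As $T_k$ is a polynomial in the entries of $A$, we can pass to the
limit in \eqref{weakdiv}.
\end{proof}

For a unit vector $a$ define the \emph{height function}
$H_a(u)=\la\phi_p(u),a\ra$, and set
\[
s(u)=\la a,u\ra,\qquad Y(u)=\con s(u)=a-s(u)u.
\]
Then $|Y|^2=1-s^2$ and $\con Y=-sI$. By \eqref{deriv}, $\con H_a=AY$
almost everywhere.

\begin{cor}\label{cor:identity}
Let $p$ be $C^{1,1}$ and $0\le k\le d$. For every real $\tau$ and every
polynomial $g$,
\begin{equation}\label{identity}
\int e^{\tau H_a}\Big(\tau g(s)\la AT_kY,Y\ra+g'(s)\la T_kY,Y\ra
-(d-k)\,s\,g(s)\,\sigma_k(A)\Big)=0 .
\end{equation}
\end{cor}

\begin{proof}
The vector field $\xi=e^{\tau H_a}g(s)Y$ is Lipschitz, and almost
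everywhere
\[
\con_X\xi=e^{\tau H_a}\big(\tau g(s)\la AY,X\ra Y
+g'(s)\la Y,X\ra Y-s\,g(s)X\big).
\]
Insert this in \eqref{weakdiv} and use \eqref{trace}.
\end{proof}

\section{Parallel bodies of constant brightness.}\label{sec:reduce}

Let $K$ and $K_0$ satisfy the assumptions on width and brightness in
Theorem~\ref{thm:rel}. For now $n\ge3$ may have either parity. After
dilating $K$, and multiplying the numbers $t$ by the same factor, we
have $w_K=w_{K_0}$. Let $p$ be given by \eqref{split}, and write $A=A_p$
and $\phi=\phi_p$.

\begin{lemma}\label{lem:const}
For each even $j$ with $2\le j\le d$ there is a constant $c_j$ such that
\begin{equation}\label{const}
\sigma_j(A_0^{-1}A)=c_j\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
The support function of $K+tK_0$ is $(1+t)h_0+p$, and
\[
\det\big((1+t)A_0+A\big)
=\sum_{j=0}^d(1+t)^{d-j}\sigma_j(A_0^{-1}A)\det A_0 .
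\]
Since $A_0$ is even and $A$ is odd, the $j$-th term has the parity of
$j$ as a function on $\s^d$. Proposition~\ref{prop:bright} therefore
gives
\begin{equation}\label{expand}
V_d\big((K+tK_0)|a^\bot\big)
=\sum_{j\text{ even}}(1+t)^{d-j}\mu_j(a),
\end{equation}
where
\[
\mu_j(a)=\frac12\int|\la a,u\ra|\,\sigma_j(A_0^{-1}A)\det A_0 .
\]
Here $\mu_0$ is the brightness of $K_0$. Put $k=\lfloor d/2\rfloor$ and
$z=(1+t)^{-2}$. By assumption the function
$z\mu_2+z^2\mu_4+\dots+z^k\mu_{2k}$ is a constant multiple of $\mu_0$
for $k$ distinct positive values of $z$. Inverting a Vandermonde matrix
gives $\mu_j=c_j\mu_0$ for $j=2,4,\dots,2k$. Now apply
Proposition~\ref{prop:inj}(1) to the bounded even function
$(\sigma_j(A_0^{-1}A)-c_j)\det A_0$.
\end{proof}

The next two statements are about arbitrary odd functions. Their proofs
are in Section~\ref{sec:main}.

\begin{mlemma}\label{ml:sign}
Let $1\le m\le d$ and $\delta>0$. There is no odd $C^{1,1}$ function $p$
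on $\s^d$ such that, almost everywhere, $\rank A_p\le m$ and
$\sigma_m(A_p)\ge\delta$. The same is true with the inequality
$\sigma_m(A_p)\le-\delta$.
\end{mlemma}

\begin{mlemma}\label{ml:parity}
Let $m$ be odd with $1\le m<d$, and let $p$ be an odd $C^{1,1}$ function
on $\s^d$. If $\rank A_p\le m$ almost everywhere, then
$\rank A_p\le m-1$ almost everywhere.
\end{mlemma}

\begin{prop}\label{prop:rank}
Either $K$ is a translate of $K_0$, or $n$ is even and $\det A\ne0$ on a
set of positive measure.
\end{prop}

\begin{proof}[Proof, assuming the main lemmas]
Let $m$ be the largest rank that $A$ has on a set of positive measure.
If $m=0$, then the Lipschitz map $\phi$ is a constant vector $v$. So
$p(u)=\la\phi(u),u\ra=\la v,u\ra$, and $K=K_0+v$.

Suppose that $m>0$ is even. At almost every point there is an
orthonormal eigenbasis of $A$ with $Ae_i=0$ for $i>m$. In this basis
only the first $m$ columns of $A_0^{-1}A$ can be nonzero, and so
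\[
c_m=\sigma_m(A_0^{-1}A)
=\sigma_m(A)\,\det\big[\la A_0^{-1}e_i,e_j\ra\big]_{i,j\le m}.
\]
By \eqref{pinch} the last determinant lies between $R^{-m}$ and
$r^{-m}$. As $\sigma_m(A)\ne0$ where the rank is $m$, we have
$c_m\ne0$. Thus almost everywhere $\sigma_m(A)$ has the sign of $c_m$
and $|\sigma_m(A)|\ge r^m|c_m|$. This contradicts Main
Lemma~\ref{ml:sign}.

Finally, if $m$ is odd, then $m=d$ by Main Lemma~\ref{ml:parity}. This
is the second alternative.
\end{proof}

This proves case (1) of Theorem~\ref{thm:rel}. Case (2) is completed in
Section~\ref{sec:even}. We now deduce the other results of the
introduction from Theorem~\ref{thm:rel}.

\begin{proof}[Proof of Theorems~\ref{thm:odd} and~\ref{thm:even}]
The number $V_1(K|a^\bot)$ is a fixed positive multiple of the integral
of $w_K$ over $\s^d\cap a^\bot$. So $K$ has constant width, by
Proposition~\ref{prop:inj}(2). By \eqref{steiner} every $K+tB$ has
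constant brightness. For odd $n$ we can now apply
Theorem~\ref{thm:rel} with $K_0=B$.

For even $n$ we must check that $h_K$ is $C^3$. A body of constant width
is a summand of a ball, so the principal curvatures of its $C^3$
boundary are positive. The Gauss map is then a $C^2$ diffeomorphism.
Its inverse is $\phi_{h_K}$, and hence $h_K$ is $C^3$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Part (1) is Theorem~\ref{thm:rel} with $K_0=B$. For part (2) normalize
the width to be $2$. Formula \eqref{expand} used only the assumption on
the width, and here it reads
\[
V_4\big((K+tB)|a^\bot\big)=(1+t)^4\kappa_4+(1+t)^2\mu_2(a)+\mu_4(a).
\]
The value and the derivative at $t=0$ are the volume and the surface
area of the shadow. If both are independent of $a$, then so are $\mu_2$
and $\mu_4$. Thus every $K+tB$ has constant brightness, and part (1)
applies.
\end{proof}

\begin{remark}\label{rmk:half}
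For a body of constant width $2$, comparing coefficients in
\eqref{steiner} and \eqref{expand} gives
\[
\kappa_{d-j}V_j(K|a^\bot)
=\sum_{i\le j,\ i\text{ even}}\binom{d-i}{j-i}\mu_i(a).
\]
So in Theorems~\ref{thm:odd} and~\ref{thm:even} it is enough that $V_1$
and $V_2,V_4,\dots$ be the same for all shadows. When $n$ is $3$ or $4$
the only nonconstant term that can occur is $\mu_2$. In these two
dimensions the shadows have equal intrinsic volumes if and only if $K$
has constant width and constant brightness.
\end{remark}

\section{Proof of the main lemmas.}\label{sec:main}

In this section $p$ is an odd $C^{1,1}$ function on $\s^d$, $A=A_p$,
$\phi=\phi_p$, and $\sigma_k=\sigma_k(A)$.

\subsection{Maxima of height functions.}
The plan for Main Lemma~\ref{ml:sign} is that of
\cite[Claim~4.4]{Howard}: show that $H_a$ attains its extreme values at
$\pm a$, and then use that $\phi$ is even. We locate a maximum by
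letting $\tau\to\infty$ in \eqref{identity}. Testing a divergence
identity against a function of one coordinate is a familiar way of
proving maximum principles for maps with positive Jacobian
(cf.~\cite[Chap.~7]{IM}).

\begin{proof}[Proof of Main Lemma~\ref{ml:sign}]
Suppose that such a $p$ exists. Then $A$ has rank exactly $m$ almost
everywhere. Let $P$ be the orthogonal projection onto its kernel. Fix a
unit vector $a$. Since $\sigma_m$ has constant sign,
\[
d\nu_\tau=\frac{e^{\tau H_a}\sigma_m\,du}{\int e^{\tau H_a}\sigma_m}
\]
is a probability measure on $\s^d$. Choose a sequence $\tau\to+\infty$
along which $\nu_\tau$ converges weakly to a probability measure $\nu$.
The function $H_a$ is continuous, and $|\sigma_m|$ lies between two
positive constants. Hence $\nu$ is supported in the set where $H_a$
attains its maximum.

Take $k=m-1$ and $g=1$ in \eqref{identity}. By \eqref{rankm},
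\[
\tau\int|(I-P)Y|^2\,d\nu_\tau
=(d-m+1)\int s\,\frac{\sigma_{m-1}}{\sigma_m}\,d\nu_\tau .
\]
The right side is bounded independently of $\tau$, and therefore
\begin{equation}\label{small}
\int|(I-P)Y|^2\,d\nu_\tau\longrightarrow0 .
\end{equation}
Next take $k=m$. The term with the factor $\tau$ vanishes by
\eqref{rankm}, which leaves
\[
\int\big(g'(s)|PY|^2-(d-m)\,s\,g(s)\big)\,d\nu_\tau=0 .
\]
Now $|PY|^2=1-s^2-|(I-P)Y|^2$. So by \eqref{small} we obtain in the
limit
\[
\int\big((1-s^2)g'(s)-(d-m)\,s\,g(s)\big)\,d\nu=0
\]
for every polynomial $g$. Put $M_j=\int s^{2j}\,d\nu$, so that $M_0=1$.
The choice $g(s)=s^{2j+1}$ gives
\[
M_{j+1}=\frac{2j+1}{2j+1+d-m}\,M_j .
\]
Thus every $M_j$ is positive and $M_{j+1}/M_j\to1$. This ratio is at
most the maximum of $s^2$ on the support of $\nu$. So the support
contains a point with $s^2=1$, that is, $H_a$ attains its maximum at $a$
or at $-a$.

As $\phi$ is even, it follows that $\max H_a=H_a(a)$. The same argument
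for $H_{-a}=-H_a$ gives $\min H_a=H_a(-a)=H_a(a)$. So $H_a$ is constant
for every $a$, and $\phi$ is constant. Then $A=0$ almost everywhere,
which contradicts $|\sigma_m|\ge\delta$.
\end{proof}

\subsection{Restriction to great spheres.}
Main Lemma~\ref{ml:parity} is in the spirit of Ferus's
theorem~\cite{Ferus} on smooth foliations by great spheres. The
foliations defined by nonsmooth functions with degenerate Hessian are
studied by Jerrard and Pakzad~\cite{JP}. For odd functions a direct
argument with Stokes' theorem is available, and we do not need those
results.

\begin{proof}[Proof of Main Lemma~\ref{ml:parity}]
Let $G\subseteq\s^d$ be a Borel set of full measure on which
\eqref{deriv} holds and $\rank A\le m$. Suppose that $\rank A=m$ on a
subset of $G$ of positive measure.

\emph{Step 1: choice of a great sphere.} Since $m<d$, we have the
standard great spheres $\s^m\subset\s^{m+1}\subseteq\s^d$. If $A(u)$ has
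rank $m$, its quadratic form is nondegenerate on every $m$-dimensional
subspace of $u^\bot$ complementary to the kernel, and so on almost every
$m$-dimensional subspace. Choose $g\in O(n)$ according to Haar measure.
For fixed $v\in\s^m$ the point $gv$ is uniformly distributed on $\s^d$.
Given $gv$, the subspace $gT_v\s^m$ is uniformly distributed among the
$m$-dimensional subspaces of $(gv)^\bot$.

By Fubini's theorem there is therefore a set of $g$ of positive measure
for which the quadratic form of $A$ is nondegenerate on the tangent
spaces of $g\s^m$ along a subset of $g\s^m$ of positive measure. Also,
for almost every $g$ the set $G$ contains almost every point of $g\s^m$
and almost every point of $g\s^{m+1}$. Fix a $g$ with all these
properties. After an orthogonal change of coordinates it is the
identity.

Let $\pi\colon\R^n\to\R^{m+1}$ be the orthogonal projection, and let
$\psi\colon\s^m\to\R^{m+1}$ be the restriction of $\pi\circ\phi$. This
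map is Lipschitz and even. For almost every $u\in\s^m$ its derivative
is the restriction of $\pi A(u)$, which maps $T_u\s^m$ to itself. Let
$J(u)$ be the determinant of this map. Since $A$ is odd and $m$ is odd,
\begin{equation}\label{Jodd}
J(-u)=-J(u).
\end{equation}
By our choice of the sphere, the set $\Omega=\{J\ne0\}$ has positive
measure in $\s^m$.

\emph{Step 2: Stokes' theorem.} Let $D$ be a closed hemisphere of
$\s^{m+1}$ with boundary $\s^m$. The Lipschitz map
$\pi\circ\phi\colon D\to\R^{m+1}$ has derivative of rank at most $m$
almost everywhere, so it pulls back every $(m+1)$-form to zero. Let $F$
be a smooth vector field on $\R^{m+1}$, and apply Stokes' theorem for
Lipschitz maps to the $m$-form $\det(F,\,\cdot\,,\dots,\cdot\,)$. The
result is
\begin{equation}\label{stokes}
\int_{\s^m}\la F(\psi(u)),u\ra\,J(u)\,du=0 .
\end{equation}
This says that the image under $\psi$ of the vector measure
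$uJ(u)\,du$ is zero. Hence \eqref{stokes} holds for all bounded Borel
vector fields $F$.

\emph{Step 3: the point $\psi(u)$ determines $\pm u$.} By
\cite[Thm~3.1.16]{Federer} there are $C^1$ maps
$\psi_i\colon\s^m\to\R^{m+1}$, $i=1,2,\dots$, such that the sets
$\{\psi=\psi_i\}$ cover almost all of $\s^m$. Almost everywhere on
$\{\psi=\psi_i\}$ the two derivatives agree. The open set on which
$\psi_i$ is an immersion is a countable union of open discs that
$\psi_i$ embeds. So there are oriented embedded $C^1$ hypersurfaces
$\Sigma_1,\Sigma_2,\dots$ of $\R^{m+1}$ whose union contains $\psi(u)$
for almost every $u\in\Omega$. For $y$ in this union, let $N(y)$ be the
unit normal at $y$ of the first $\Sigma_l$ containing $y$. Put $N(y)=0$
for other $y$. Then $N$ is a bounded Borel vector field.

Almost every $u\in\psi^{-1}[\Sigma_l]$ is a density point of that set at
which $\psi$ is differentiable. At such a point the image of $\psi'(u)$
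lies in $T_{\psi(u)}\Sigma_l$. If also $u\in\Omega$, this image is all of
$T_u\s^m$. Thus there is a Borel set $\Omega'\subseteq\Omega$, of full
measure in $\Omega$, such that
\begin{equation}\label{normal}
N(\psi(u))=\pm u\qquad\text{for all }u\in\Omega'.
\end{equation}

\emph{Step 4: there is no cancellation in \eqref{stokes}.} By
\eqref{Jodd} and \eqref{normal} there are a sign $\eta$ and a compact
set $Z\subseteq\Omega'$ of positive measure on which $J>0$ and
$N(\psi(u))=\eta u$. Let $F$ equal $\eta N$ on the compact set $\psi[Z]$
and zero elsewhere. If $u\in\Omega'$ and $\psi(u)\in\psi[Z]$, then
\eqref{normal} shows that $u\in Z\cup(-Z)$. So the integrand of
\eqref{stokes} vanishes almost everywhere outside $Z\cup(-Z)$. For
$u\in Z$ its value at $u$ is $J(u)$. As $\psi$ is even, its value at
$-u$ is $\la u,-u\ra J(-u)=J(u)$ as well. The integral is therefore
$2\int_ZJ\,du>0$, a contradiction.
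\end{proof}

This completes the proof of Theorem~\ref{thm:odd}, of the Corollary, and
of case (1) of Theorem~\ref{thm:rel}.

\section{Vector bundles and the even dimensional case.}\label{sec:even}

In this section $A=A_p$ and $T=T_{d-1}$ is its adjugate, so that
$TA=(\det A)I$. Note that $T\ne0$ exactly where $\rank A\ge d-1$. The
first lemma is a form of the fact that there are no closed minimal
hypersurfaces in $\R^n$.

\begin{lemma}\label{lem:minimal}
Let $h_0$ be the support function of a regular gauge, and let $p$ be a
$C^3$ function on $\s^d$. If $\tr(TA_0)=0$ almost everywhere, then
$\det A=0$ everywhere.
\end{lemma}

\begin{proof}
We first show that $T(u)=0$ whenever $\det A(u)=0$. If not, $T(u)$ is
self-adjoint of rank one. Then $|\tr(T(u)M)|\ge r\|T(u)\|>0$ for all
self-adjoint $M$ with $rI\le M\le RI$. By \eqref{pinch} and the
continuity of $T$, it follows that $\tr(TA_0)\ne0$ almost everywhere
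near $u$. This is contrary to the hypothesis.

The tensor $T$ is $C^1$, and any arc joining two points at which
$\det A$ has different signs contains a zero of $T$. Hence
$\widehat T=\sgn(\det A)\,T$ is Lipschitz. Its divergence vanishes on the
open set $\{\det A\ne0\}$, by Proposition~\ref{prop:div}. It also
vanishes almost everywhere on $\{\det A=0\}$, since the derivative of a
Lipschitz tensor is zero almost everywhere on its zero set. Thus
$\int\tr(\widehat T\con\xi)=0$ for every Lipschitz vector field $\xi$.

Take $\xi=h_0\con p-p\con h_0$. The self-adjoint part of $\con\xi$ is
$h_0A-pA_0$, and so
\[
0=\int\big(h_0\tr(\widehat TA)-p\tr(\widehat TA_0)\big)
=d\int h_0\,|\det A| .
\]
As $h_0>0$, the lemma follows.
\end{proof}

We use the following theorem of Adams~\cite[Thm~7.3]{Adams}.

\begin{thm}\label{thm:adams}
Let $L$ be the tautological real line bundle over $\R P^d$, and let
$\lambda$ be the class of its complexification in the complex $K$-theory
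ring $K(\R P^d)$. Then $1-\lambda$ has additive order
$2^{\lfloor d/2\rfloor}$.
\end{thm}

The use of such results to find singular matrices in odd families goes
back to Adams, Lax and Phillips~\cite{ALP}. Linear spaces of symmetric
matrices of high rank are treated by Causin and Pirola~\cite{CP}. We
need a version in which the matrices act on the varying space $u^\bot$
and the rank may jump.

\begin{prop}\label{prop:corank}
Let $n\ge10$ be even, and let $A(u)$ be a self-adjoint map of $u^\bot$
that depends continuously on $u\in\s^d$ and satisfies $A(-u)=-A(u)$.
Then $\rank A(u)\le d-2$ for some $u$.
\end{prop}

\begin{proof}
Suppose not, so that the adjugate $T$ is nowhere zero. Let $Q$ be the
bundle over $\R P^d$ with fiber $u^\bot$ at $\pm u$, and give $\End Q$
the inner product $\la M,M'\ra=\tr(M^*M')$. As $d-1$ is even,
$T(-u)=T(u)$. So $T$ and $I$ are both nowhere zero sections of $\End Q$.
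Let $\mathcal E$ be the orthogonal complement of $T$ in $\End Q$, and let
$\mathcal F=\End Q/\R I$. Both bundles have rank $d^2-1$.

Write $M\in\mathcal E_{\pm u}$ as $M=W+S$, with $W$ skew-adjoint and $S$
self-adjoint. Then $\la S,T\ra=0$. Define
\[
\Psi_u(M)=WA(u)+A(u)S\pmod{\R I}.
\]
We claim that $\Psi_u$ is injective. Suppose that $WA+AS=\gamma I$. Since
$W$ and $AWA$ are skew-adjoint,
\[
\la I,WA\ra=\tr(WA)=0,\qquad\la AS,WA\ra=\tr(SAWA)=0 .
\]
Taking the inner product of the equation with $WA$ therefore gives
$WA=0$. As $\rank A\ge d-1$, the skew-adjoint map $W$ has rank at most
one, and so $W=0$. Now $AS=\gamma I$, and multiplication by $T$ gives
$(\det A)S=\gamma T$. Since $S$ is orthogonal to $T\ne0$, we get
$\gamma=0$ and $AS=0$. If $A$ is invertible, then $S=0$. Otherwise $S$
and $T$ are both multiples of the orthogonal projection onto the line
$\ker A$, and $\la S,T\ra=0$ again gives $S=0$. This proves the claim.

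Since $\Psi_{-u}=-\Psi_u$, the formula $M\mapsto u\otimes\Psi_u(M)$
defines an isomorphism of bundles $\mathcal E\cong L\otimes\mathcal F$.
Let $q\in K(\R P^d)$ be the class of the complexification of $Q$. The
complexifications of $\mathcal E$ and $\mathcal F$ both have class
$q^2-1$, so
\[
(q^2-1)(1-\lambda)=0 .
\]
The bundles $Q\oplus L$ and $L\otimes L$ are trivial. Thus $q=n-\lambda$
and $\lambda^2=1$, whence $q(1-\lambda)=(n+1)(1-\lambda)$. It follows
that $n(n+2)(1-\lambda)=0$. By Theorem~\ref{thm:adams},
\begin{equation}\label{divides}
2^{n/2-1}\ \text{ divides }\ n(n+2).
\end{equation}
One of $n$ and $n+2$ is twice an odd number, so the largest power of two
dividing their product is at most $2(n+2)$. For $n\ge12$ this is less
than $2^{n/2-1}$. For $n=10$, \eqref{divides} would say that $16$ divides
$120$. In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of case (2) of Theorem~\ref{thm:rel}]
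We use the notation of Section~\ref{sec:reduce}. The function $p$ is
$C^3$ by \eqref{split}. Comparing the coefficients of $t$ in
$\det(A+tA_0)=\det A_0\,\det(A_0^{-1}A+tI)$, and using \eqref{const} for
the even index $d-1$, we find
\[
\tr(TA_0)=\sigma_{d-1}(A_0^{-1}A)\det A_0=c_{d-1}\det A_0
\]
almost everywhere. If $c_{d-1}\ne0$, then by \eqref{pinch} the norm of
$T$ is bounded below by a positive constant almost everywhere, and by
continuity everywhere. This contradicts Proposition~\ref{prop:corank}.
So $c_{d-1}=0$, and Lemma~\ref{lem:minimal} shows that $\det A$ vanishes
identically. By Proposition~\ref{prop:rank}, $K$ is a translate of
$K_0$.
\end{proof}

This also completes the proof of Theorem~\ref{thm:even}. The condition
\eqref{divides} is satisfied for $n=4$, $6$ and $8$, which is why these
dimensions are left open.

\end{document}
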